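\documentclass[oneside,reqno,11pt]{amsart}
\usepackage{amssymb,mathtools,geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title[Dense polymers with crossings]{Dense polymers with crossings, Eulerian circuits, and the size exponent in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

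\begin{abstract}
A uniformly random Eulerian circuit of a region of the square lattice is a model of a fully packed polymer that may cross itself. Such polymers are predicted to have size exponent $1/2$, with logarithmic corrections. We prove that the exponent is $1/2$ and that the corrections are at most polylogarithmic in the total length: in a circuit of length $n$, a piece of length $t$ has mean square diameter between $t/8$ and $Ct(\log n)^{28}$. The main step is a bound on the winding numbers of the circuit, valid on every planar Eulerian graph of degree at most four. Our tools are loop erasure, a coupling of Pfaffian measures, and a determinant identity in harmonic coordinates.
\end{abstract}
\maketitle

\section{Introduction and main results}

\subsection{Introduction}
Let $L\ge1$, and let $\Gamma_L\subset\Z^2$ be the graph formed by the sides of the unit squares $(i,j)+[0,1]^2$ with $|i|+|j|\le L$. Each edge lies on exactly one of the $(L+1)^2$ squares with $i+j\equiv L\pmod 2$. Thus $\Gamma_L$ has $n=4(L+1)^2$ edges, and every vertex has degree $2$ or $4$. An \emph{Eulerian circuit} of a graph with $n$ edges is an $n$-periodic walk $(X_t)_{t\in\Z}$ that traverses each edge exactly once per period, in either direction. We choose $X$ uniformly among all Eulerian circuits.

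This is the fully packed self-avoiding trail: a polymer that fills its container and never reuses a bond, but whose strands may cross, as they do in a thin film. Dense planar polymers are predicted to have \emph{size exponent} $1/2$, meaning that a piece of length $t$ has diameter about $t^{1/2}$ \cite{dG79,DS87}. When crossings are allowed, Semenov and Johner \cite{SJ03} predicted a mean square size of order $t\log t$. Jacobsen, Read and Saleur \cite{JRS03} argued that crossings put the model in a different universality class, the Goldstone phase, which has the exponents of Brownian motion with logarithmic corrections; see also \cite{NSSO13}. We prove the following.
\begin{itemize}
\item The size exponent of $X$ is $1/2$, and the correction is at most a power of $\log n$ (Theorem~\ref{thm:size}). In particular, only polylogarithmically many strands travel a distance of order $L$, although there is room for order $L$ of them.
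\item With high probability, the winding number of $X$ around every face is at most a power of $\log n$ (Theorem~\ref{thm:winding}). This uses the lattice only through a bound on effective resistances.
\end{itemize}

Eulerian circuits \emph{without} crossings correspond to spanning trees, which makes that model solvable \cite{Kas63}. Its scaling limit is $\mathrm{SLE}_8$ \cite{LSW04}, also in the natural parametrization \cite{HS18}. The supercritical self-avoiding walk is known to be space-filling in the sense that it leaves no large holes \cite{DKY14}, but this does not bound the size of its pieces. With crossings, the bijection with trees is lost, and counting Eulerian circuits of planar $4$-regular graphs is \#P-complete \cite{GS12}. We know of no earlier upper bound on the size exponent of $X$ other than the trivial bound $1$.

\subsection{Main results}
Throughout, $C$ denotes an absolute constant whose value may change. The \emph{quadratic variation} of an $n$-periodic sequence $z$ in a Euclidean space is
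\[
[z]=\max\Big\{\sum_{i=1}^k|z_{t_{i+1}}-z_{t_i}|^2\ :\ t_1<\dots<t_{k+1}=t_1+n\Big\}.
\]

\begin{thm}\label{thm:size}
The uniform Eulerian circuit of $\Gamma_L$ satisfies $\E[X]\le Cn(\log n)^{28}$, where $[X]$ is its quadratic variation. Consequently, for $1\le t\le n$,
\begin{equation}\label{eq:size}
t/8\le \E\big(\diam\{X_0,\dots,X_t\}\big)^2\le Ct(\log n)^{28}.
\end{equation}
\end{thm}

For the second result, let $\Gamma$ be any finite connected simple plane graph with $n$ edges and all degrees in $\{2,4\}$. Set
\begin{equation}\label{eq:s}
s=\log n+\max_{v,v'}R_{\mathrm{eff}}(v,v'),
\end{equation}
where $R_{\mathrm{eff}}$ is the effective resistance for unit conductances. For a face $x$, let $H(x)$ be the winding number of one period of $X$ around $x$. It vanishes on the outer face $x_\infty$.

\begin{thm}\label{thm:winding}
For the uniform Eulerian circuit of $\Gamma$, we have $\max_xH(x)^2\le Cs^{23}$ with probability at least $1-4n^{-2}$.
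\end{thm}

\begin{rem}
The estimate \eqref{eq:size} gives the exponent $1/2$ whenever $\log t/\log\log n\to\infty$. It does not give the exact correction $\log t$ predicted in \cite{SJ03}, which we do not prove in either direction. We have not tried to optimize the powers $23$ and $28$.
\end{rem}

\subsection{Source of the bound on winding numbers}
We condition on the orientation that $X$ gives to the edges. Two estimates are then available, up to logarithms. First, $X$ decomposes into simple cycles with independent orientations, so $H^2$ is bounded by a number of cycles. Second, the number of large cycles is bounded by the diffusivity of the random walk that follows the orientation. That walk has stream function $H$, and the usual bound on its diffusivity is of order $1+H^2$ (compare \cite{KT17}). So far the argument is circular. In the plane, however, $H^2$ controls the \emph{determinant} of the diffusivity, which gains a square root.

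We need a version of this fact on thin strips. Let $\T^2=\R^2/\Z^2$ and $\delta\in(0,1/4)$. For $y\in\R/\Z$, let $S_y\subset\T^2$ be the open strip on which the second coordinate is within $\delta$ of $y$. We write $\overline{\ba}(y)=\ba(S_y)/(2\delta)$ for the average of a measure or function $\ba$ over $S_y$, and $\Var_y$ for variance under the uniform law on $S_y$.

\begin{prop}\label{prop:det}
Let $\ba$ be a finite measure on $\T^2$ with values in symmetric $2\times2$ matrices, and let $H$ be a bounded function. Suppose that both rows of
\[
\bm=\ba+H\begin{pmatrix}0&1\\-1&0\end{pmatrix}
\]
are divergence-free. Then $\overline{a}_{22}$ is a.e.\ constant, and for every smooth probability density $\psi$ on $\T^2$,
\begin{equation}\label{eq:det}
\int_0^1\det\overline{\ba}(y)\,\dif y\le\int_0^1\Var_y(H)\,\dif y+\int_{\T^2}\det(\psi*\ba).
\end{equation}
\end{prop}

\begin{proof}
At a frequency $k\ne0$, the Fourier coefficients of both rows of $\bm$ are multiples of $k^\perp$. Parseval's identity therefore gives $\int\det(\psi*\bm)=\det\bm(\T^2)$. The second column of $\overline{\bm}$ is constant, so $\int\det\overline{\bm}\,\dif y=\det\bm(\T^2)$ as well. Hence
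\[
\int_0^1\big(\det\overline{\ba}+\overline H^2\big)\,\dif y=\int_{\T^2}\big(\det(\psi*\ba)+(\psi*H)^2\big).
\]
To conclude, note that $\int(\psi*H)^2\le\int H^2=\int(\overline H^2+\Var_y H)\,\dif y$.
\end{proof}

We will apply this with $\ba$ the quadratic variation measure of the random walk in harmonic coordinates. Planarity makes these coordinates an embedding, and then the last term of \eqref{eq:det} is negligible. Related uses of divergence-free fields and harmonic coordinates are classical for two-dimensional composites with a Hall effect; see \cite{Mil88,AN01}.

\subsection*{Organization of the paper}
Section~\ref{sec:cycles} introduces the cycle decomposition. Section~\ref{sec:qv} bounds quadratic variations along the circuit for a fixed orientation. Section~\ref{sec:harmonic} constructs the harmonic coordinates, and Section~\ref{sec:proofs} completes the proofs of Theorems~\ref{thm:size} and~\ref{thm:winding}. Appendix~\ref{sec:known} states the two results from the literature on which the proofs depend.

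\section{The cycle decomposition and the winding numbers}\label{sec:cycles}

From now on we insert a vertex in the middle of every edge of $\Gamma$. This leaves the circuits unchanged up to their time parametrization, doubles $n$, and increases $s$ by at most a constant factor. We keep the notation $\Gamma,n,s$ for the subdivided graph, whose vertex set $V$ satisfies $n/2\le|V|\le n$.

Let $O$ be the orientation of the edges given by $X$, and let $\E^O$ denote expectation given $O$. Given $O$, the circuit is uniform among the Eulerian circuits of the directed graph $O$, and $H$ is deterministic. An edge $e$ runs from $e^-$ to $e^+$. For a function $f$ on $V$, put
\[
\nabla_ef=f(e^+)-f(e^-),\qquad \cL f(v)=\sum_{e:\,e^-=v}\nabla_ef,\qquad\cE(f)=\frac12\sum_e|\nabla_ef|^2.
\]
Since in-degrees equal out-degrees, and by \eqref{eq:s}, real functions satisfy
\begin{equation}\label{eq:energy}
\cE(f)=-\langle f,\cL f\rangle\qquad\text{and}\qquad (f(v)-f(v'))^2\le2s\,\cE(f).
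\end{equation}

Fix a vertex $o$ of degree $2$. Follow $X$ for one period starting from $o$, erasing each cycle as soon as it closes. This partitions the edges into simple cycles $c_1,\dots,c_k$, numbered in order of erasure. Sums over $c$ will always run over these cycles. The \emph{heap} of $X$ is the set of unoriented cycles, together with the order of the two cycles through each vertex of degree $4$. The next lemma is a case of Viennot's correspondence between walks and heaps of cycles \cite{Vie86}; the proof is Wilson's cycle popping \cite{Wil96}.

\begin{lem}\label{lem:signs}
Given the heap, the orientations of the cycles are independent and uniform.
\end{lem}

\begin{proof}
The $i$th departure of $X$ from a vertex is along the $i$th cycle through that vertex. So the heap and the orientations determine the circuit started at $o$. It suffices to show that every choice of orientations arises.

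Orient the cycles arbitrarily and walk from $o$ according to this rule. The walk can continue until it returns to $o$. We claim that each cycle it erases belongs to the heap, and is at that moment the first unerased cycle at each of its vertices. Suppose this has held so far, and let $c(v)$ be the first unerased cycle at $v$. The current loop-erased path leaves each of its vertices $v$ along $c(v)$. If the next vertex is $v'$, then $c(v)$ contains $v'$, so the index of $c(v')$ is at most that of $c(v)$. Around a closed cycle these indices must all agree, which proves the claim.

On returning to $o$, the walk erases $c_k$. Each $c_i$ with $i<k$ shares a vertex with a cycle of larger index, namely the vertex at which $X$ closed it. By the claim and downward induction, all the cycles have been erased. The walk is therefore an Eulerian circuit with the given heap.
\end{proof}

Let $d(x,x')$ be the number of cycles separating the faces $x$ and $x'$. We call $O$ \emph{good} if
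\begin{equation}\label{eq:good}
(H(x)-H(x'))^2\le16s\,\E^Od(x,x')\qquad\text{for all faces }x,x'.
\end{equation}

\begin{lem}\label{lem:good}
The orientation $O$ is good with probability at least $1-4n^{-2}$.
\end{lem}

\begin{proof}
Given the heap, $H(x)-H(x')$ is a sum of $d(x,x')$ independent signs. By Hoeffding's inequality, the event $\{(H(x)-H(x'))^2>8s\,d(x,x')\}$ has probability at most $2\e^{-4s}\le 2n^{-4}$. If $O$ violates \eqref{eq:good} at $(x,x')$, then by Markov's inequality this event has conditional probability at least $1/2$. A union bound over the at most $n^2$ pairs finishes the proof.
\end{proof}

\section{Quadratic variation along the circuit}\label{sec:qv}

Here $O$ is fixed. We show that a function varies along $X$ little more than it would along the random walk with generator $\cL$. We write $\osc_c\phi$ for the diameter of the set of values of $\phi$ on $c$.

\begin{prop}\label{prop:qv}
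Let $\phi\colon V\to[-1,1]$. Suppose that $j$ and $\rho$ satisfy
\begin{equation}\label{eq:jrho}
\langle g,\cL\phi\rangle=\sum_ej_e\nabla_eg+\sum_v\rho(v)g(v)\qquad\text{for all }g\colon V\to\R,
\end{equation}
and set $K=1+\cE(\phi)+\sum_ej_e^2+\sum_v|\rho(v)|$. Then
\[
\E^O[\phi(X)]\le Cs^5K\qquad\text{and}\qquad\E^O\sum_c(\osc_c\phi)^2\le Cs^6K,
\]
where $[\phi(X)]$ is the quadratic variation of $(\phi(X_t))_t$.
\end{prop}

We will compare $X$ with a system of short strands. A \emph{transition system} is a permutation $\pi$ of the edges with $(\pi e)^-=e^+$. It amounts to a binary choice $\xi_v=\pm1$ at each vertex of degree $4$. Up to time shifts, the Eulerian circuits are the transition systems with one orbit. For a set $M$ of \emph{marked} edges, let $\mathcal T_M$ be the set of transition systems all of whose orbits meet $M$. For $\pi\in\mathcal T_M$, let $m(e)$ be the first marked edge in the sequence $e,\pi e,\pi^2e,\dots$.

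The permutation matrix $\Pi$ of $\pi$ depends on each $\xi_v$ through a term of rank one. Hence every minor of $I-\Pi$ is affine in each $\xi_v$, and its mean over independent uniform signs is its value at $\xi=0$. At $\xi=0$, the matrix $\Pi$ becomes the transition matrix $P$ of the directed random walk, viewed on edges. This gives the following variant of the BEST theorem \cite{AB51}.

\begin{lem}\label{lem:marks}
Mark the edges independently with probabilities $p_e\in(0,1]$, take an independent uniform transition system $\pi$, and condition on $\pi\in\mathcal T_M$. Then $m(e)$ has the law of the edge at which the $P$-chain started from $e$ dies, if it is killed with probability $p_{e'}$ at each visit to each edge $e'$.
\end{lem}

\begin{proof}
Let $Z$ be the diagonal indicator matrix of the unmarked edges. If $\pi\in\mathcal T_M$, then $Z\Pi$ is nilpotent. Otherwise, the rows of $I-Z\Pi$ indexed by an unmarked orbit sum to zero. It follows that
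\[
\mathbf 1\{\pi\in\mathcal T_M\}=\det(I-Z\Pi),\qquad
\mathbf 1\{\pi\in\mathcal T_M,\ m(e)=e'\}=\mathbf 1\{e'\in M\}\operatorname{adj}(I-Z\Pi)_{ee'}.
\]
The last cofactor does not involve row $e'$. Both minors are affine in each $\xi_v$ and in each entry of $Z$. Taking expectations and dividing, we find that $m(e)=e'$ has conditional probability $p_{e'}\big((I-(\E Z)P)^{-1}\big)_{ee'}$, as claimed.
\end{proof}

To remove the marks, we use an analogue of the covering property of uniform spanning trees \cite{FM92}. The passage from an orthogonal matrix to a coupling at the end of the proof is an argument of Aaronson \cite{Aar05}.

\begin{lem}\label{lem:cover}
Consider a uniform Eulerian circuit of a directed graph with all out-degrees at most $2$. Let $v$ be a vertex at which both values of $\xi_v$ occur. The two conditional laws given $\xi_v$ can be coupled so that they differ at exactly one vertex other than $v$.
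\end{lem}

\begin{proof}
Let $A$ be the skew-symmetric matrix of Theorem~\ref{thm:bouchet}, and encode a transition system by the set $S$ of vertices at which it differs from the reference circuit. In the exterior algebra with orthonormal basis $(\mathbf e_S)$, consider
\[
\exp\Big(\sum_{u<u'}A_{uu'}\,\mathbf e_u\wedge\mathbf e_{u'}\Big)=\sum_S\operatorname{Pf}(A_S)\,\mathbf e_S=\Psi_0+\mathbf e_v\wedge\Psi_1,
\]
where $\Psi_0$ and $\Psi_1$ do not involve $v$. The two conditional laws $\mu_0,\mu_1$ of $S\setminus\{v\}$ are proportional to the squared coefficients of $\Psi_0,\Psi_1$.

Let $B$ be $A$ with row and column $v$ deleted, and let $a$ be row $v$ of $A$. Then $\Psi_1=a\wedge\Psi_0$, and the interior product with a vector $b$ satisfies $\iota_b\Psi_0=(B^{\mathsf T}b)\wedge\Psi_0$. As $B$ is skew-symmetric, we can solve $(I+B^{\mathsf T})b=a$. The operator $\gamma=b\wedge{}+\iota_b$ then maps $\Psi_0$ to $\Psi_1$. It is symmetric with $\gamma^2=|b|^2I$, so $\gamma/|b|$ is orthogonal. It only connects sets that differ in one element.

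If $\mathcal A$ is a family of sets and $\mathcal N$ is the family of their neighbors in this sense, then
\[
\mu_1(\mathcal A)=\frac{\|\mathbf 1_{\mathcal A}\gamma\mathbf 1_{\mathcal N}\Psi_0\|^2}{|b|^2\|\Psi_0\|^2}\le\mu_0(\mathcal N).
\]
The weighted form of Hall's theorem now gives the coupling.
\end{proof}

\begin{lem}\label{lem:unmark}
For $M\neq\emptyset$, a uniform element of $\mathcal T_M$ and a uniform Eulerian circuit of $O$ can be coupled so that they differ at no more than $3s|M|$ vertices.
\end{lem}

\begin{proof}
Choose $k=2^\ell$ with $|M|\le k<2|M|$. Select $k$ disjoint short segments of the marked edges, at least one in each, and label them by $\{0,1\}^\ell$. Put $\ell$ new vertices on each segment. For each $i$, identify the $i$th vertices of any two segments whose labels differ only in the $i$th bit. This inserts a butterfly network with $k\ell/2\le3s|M|$ vertices into $O$. Call the new directed graph $O'$.

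A transition system of $O'$ consists of a transition system $\pi$ of $O$ and a setting of the new vertices. It can have one orbit only if $\pi\in\mathcal T_M$. In that case $\pi$ matches the exits of the network to its entrances by a $k\times k$ permutation matrix $T$, and the setting matches entrances to exits by a permutation matrix $W$. The indicator of having one orbit is any principal minor of $I-WT$ of size $k-1$. Each new sign enters $W$ through a term of rank one, and when all of these signs are replaced by $0$, every entry of $W$ equals $1/k$. The fraction of settings that give one orbit is therefore $1-(k-1)/k=1/k$, whatever $T$ is.

Hence a uniform Eulerian circuit of $O'$ induces a uniform element of $\mathcal T_M$. Conditioning it to follow the original segments at all new vertices gives a uniform Eulerian circuit of $O$. We impose these conditions one at a time. Each intermediate law is uniform on the Eulerian circuits of a directed graph, obtained by splitting the conditioned vertices. By Lemma~\ref{lem:cover}, each step changes at most one vertex of $O$.
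\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:qv}]
Fix $\eta\in(0,2]$, let $\lambda=11s/\eta$, and put $(\tilde\phi,\tilde\jmath,\tilde\rho)=\lambda(\phi,j,\rho)$. Define
\[
\zeta(v)=|\tilde\rho(v)|+\sum_{e\ni v}\big((\nabla_e\tilde\phi)^2+\tilde\jmath_e^{\,2}\big),\qquad\text{so that}\qquad\sum_v\zeta(v)\le4\lambda^2K.
\]
Let $V_0=\{\zeta\le1\}$. Set $h=3\zeta+1/n$ on $V_0$ and $h=\infty$ elsewhere. Consider the walk with generator $\cL$, killed at rate $h$, and let $G=(h-\cL)^{-1}$ be its Green's function on $V_0$.

We first bound $G$ by the Combes--Thomas method \cite{CT73}. Let $f$ vanish off $V_0$, and write $f_\pm=f(e^\pm)$ and $d_e=\nabla_e\tilde\phi$. If $f_-f_+\ne0$ then $|d_e|\le1$, so
\begin{align*}
\langle f,\e^{-\tilde\phi}\cL(\e^{\tilde\phi}f)\rangle&=-\cE(f)+\sum_e(\e^{d_e}-1)f_-f_+\\
&\le-\cE(f)+\langle f^2,\cL\tilde\phi\rangle+\sum_e\big(d_ef_-\nabla_ef+d_e^2|f_-f_+|\big)\le3\sum_v\zeta(v)f(v)^2.
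\end{align*}
In the last step we used \eqref{eq:jrho} with $g=f^2$, together with
\[
\big(d_ef_-+\tilde\jmath_e(f_-+f_+)\big)\nabla_ef\le\tfrac12(\nabla_ef)^2+2(d_e^2+\tilde\jmath_e^{\,2})(f_-^2+f_+^2).
\]
Thus $\e^{-\tilde\phi}G\e^{\tilde\phi}$ has operator norm at most $n$. The same holds with $-\tilde\phi$ in place of $\tilde\phi$, so
\begin{equation}\label{eq:offdiag}
G(v,v')\le n\,\e^{-|\tilde\phi(v)-\tilde\phi(v')|}.
\end{equation}
For the diagonal, take $f=G(\cdot,v)$. Then $f(v)\ge\cE(f)+n^{-1}\sum f^2$, while averaging \eqref{eq:energy} over $v'$ gives $f(v)^2\le4s\,\cE(f)+4n^{-1}\sum f^2$. Hence $G(v,v)\le4s$.

Next we apply Lemma~\ref{lem:marks}, taking $p_e$ to be the probability that the killed walk dies during a given visit to $e^+$. Then $m(e)^+$ is distributed as the place of death of the walk started at $e^+$. In particular, an edge with $e^+=v\in V_0$ is marked with probability at most $h(v)G(v,v)$. Since $|V\setminus V_0|\le\sum\zeta$, we obtain
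\begin{equation}\label{eq:M}
\E|M|\le Cs\lambda^2K.
\end{equation}
The walk jumps or dies at total rate at most $6$ in $V_0$, and $\tilde\phi$ changes by at most $1$ in a jump out of $V_0$. By \eqref{eq:offdiag}, outside an event of probability at most $6n^3\e^{-4s}\le6/n$,
\begin{equation}\label{eq:short}
|\tilde\phi(m(e)^+)-\tilde\phi(e^+)|\le4s+1\le5s\qquad\text{for all }e.
\end{equation}

Given $M$, the system $\pi$ is uniform in $\mathcal T_M$, and we couple it with $X$ by Lemma~\ref{lem:unmark}. Call an edge \emph{special} if it is marked or has different successors in $\pi$ and in $X$. There are at most $7s|M|$ special edges. Let $e_t$ be the edge from $X_{t-1}$ to $X_t$. If none of $e_t,\dots,e_{t'-1}$ is special, then $m(e_t)=m(e_{t'})$, and \eqref{eq:short} gives $|\phi(X_{t'})-\phi(X_t)|<\eta$.

Let $N_\eta$ be the largest number of increments of $\phi(X)$ of size at least $\eta$ in a partition of one period. By \eqref{eq:M} and the trivial bound $N_\eta\le n$,
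\[
\E^ON_\eta\le7s\,\E|M|+6\le Cs^4K\eta^{-2}.
\]
Increments smaller than $2/n$ contribute at most $4$ to $[\phi(X)]$. Summing over dyadic $\eta\in[1/n,2]$ proves the first claim.

For the second claim, let $\mathsf U$ be the total number of upcrossings of the intervals $[i\eta,(i+1)\eta]$, $i\in\Z$, by $\phi(X)$ during the period starting at $o$. After linear interpolation, these upcrossings occupy disjoint time intervals. By convexity, interpolation does not change the quadratic variation. So $\eta^2\mathsf U\le[\phi(X)]$.

Erasing a cycle increases none of the upcrossing counts. If $\osc_c\phi\ge4\eta$, then one of the intervals lies between the value at the base point of $c$ and another value on $c$. The cycle crosses this interval in both directions, so erasing it lowers the total count by at least one. Therefore
\[
\#\{c:\osc_c\phi\ge4\eta\}\le\eta^{-2}[\phi(X)].
\]
Another dyadic sum gives $\sum_c(\osc_c\phi)^2\le Cs[\phi(X)]+C$.
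\end{proof}

\section{Construction of harmonic coordinates}\label{sec:harmonic}

Fix $O$, a face $x_0$ with $H(x_0)\ne0$, and $\delta\in(0,1/4)$. We construct an angular coordinate $\theta$ and a radial coordinate $r$ around $x_0$. We then bound the energy of $\theta$ in terms of the cycles, and the cycles in terms of that energy.

Choose distinct vertices $v_0\in\partial x_0$ and $v_1\in\partial x_\infty$ of degree $2$. On the sphere, draw a loop at $v_0$ inside $x_0$ and a loop at $v_1$ inside $x_\infty$. Delete the two discs that they bound, and glue the loops so that $v_0$ and $v_1$ become one vertex $v_*$. We obtain a torus, and we call the glued loop the \emph{seam}. Identify the torus with $\T^2$, preserving orientation, so that the annulus between the loops becomes $(\R/\Z)\times[0,1]$ with $v_0$ at height $0$.

The boundary of the $2$-chain $\sum_xH(x)\,x$ is a flow $\omega$. It has weight $1$ on each edge of $O$ and weight $|H(x_0)|$ on the suitably oriented seam. Choose a simplicial triangulation of $\T^2$ whose edges contain a subdivision of $\Gamma$ and of the seam. Give each directed edge of the triangulation the weight $\omega^\varepsilon_e=\omega_e+\varepsilon$, where $\omega_e=0$ unless $e$ follows the flow.

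We seek a map $U^\varepsilon=\mathrm{id}+g^\varepsilon$ on the lifted vertices, with $g^\varepsilon$ periodic and $g^\varepsilon(v_*)=0$, such that
\begin{equation}\label{eq:balance}
\sum_{e:\,e^-=v}\omega_e^\varepsilon\nabla_eU^\varepsilon=0\qquad\text{for every vertex }v.
\end{equation}
The weights have equal inflow and outflow at each vertex, so the only solvability condition is $\sum_e\omega^\varepsilon_e\nabla_e\mathrm{id}=0$. This holds because $\omega$ is a boundary. By Theorem~\ref{thm:tutte}, the piecewise linear extension of $U^\varepsilon$ is a homeomorphism of $\T^2$.

Pairing \eqref{eq:balance} with $g^\varepsilon$ gives
\[
\frac12\sum_e\omega_e^\varepsilon|\nabla_eg^\varepsilon|^2=\sum_e\omega_e\,g^\varepsilon(e^-)\cdot\nabla_e\mathrm{id}-\frac\varepsilon2\sum_e\nabla_eg^\varepsilon\cdot\nabla_e\mathrm{id}.
\]
As $\varepsilon\to0$, the function $g^\varepsilon$ therefore stays bounded on the support of $\omega$, which is connected. Elsewhere it solves a Dirichlet problem with coefficients independent of $\varepsilon$, so it is bounded there too. Let $U=(\theta,r)$ be a subsequential limit of $U^\varepsilon$. By \eqref{eq:balance}, the vertices that subdivide an edge of $O$ or the seam all have the same image as its head. The images of the edges form a possibly degenerate T-graph, as in \cite{KS04}.

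On $\Gamma$, we may view $r$ as a function with $r(v_0)=0$ and $r(v_1)=1$. We view $\theta$ as an $\R/\Z$-valued function with real increments $\nabla_e\theta$. These increments sum to $\pm1$ along a simple cycle that surrounds $x_0$, and to $0$ along any other simple cycle. Moreover,
\begin{equation}\label{eq:harm}
\cL r=\cL\theta=0\qquad\text{on }V\setminus\{v_0,v_1\}.
\end{equation}
The maximum principle gives $0\le r\le1$. By \eqref{eq:energy}, the number $\kappa=\cE(r)=-\cL r(v_1)$ satisfies
\begin{equation}\label{eq:kappa}
1/(2s)\le\kappa\le1.
\end{equation}

For a directed edge $e$, let $\nu_e$ be the image of $(1-t)\,\dif t$ under the map $t\mapsto U^\varepsilon(e^-)+t\nabla_eU^\varepsilon$ from $[0,1]$ to $\T^2$. Define
\[
\ba^\varepsilon=\sum_e\omega_e^\varepsilon\,(\nabla_eU^\varepsilon\otimes\nabla_eU^\varepsilon)\,\nu_e,
\]
and define $\ba$ in the same way from $\omega$ and $U$. Then $\overline{\ba}^\varepsilon(y)\to\overline{\ba}(y)$ boundedly for a.e.\ $y$. Let $H^\varepsilon$ be the function equal to $H(x)$ on the image under $U^\varepsilon$ of each face $x$.

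For a smooth vector field $F$, Taylor's formula shows that its line integral along the image of $e$ is
\[
F(U^\varepsilon(e^-))\cdot\nabla_eU^\varepsilon+\int DF:(\nabla_eU^\varepsilon\otimes\nabla_eU^\varepsilon)\,\dif\nu_e.
\]
Sum this with weights $\omega_e^\varepsilon$. The first terms cancel by \eqref{eq:balance}, and Green's theorem gives
\[
\int H^\varepsilon(\partial_1F_2-\partial_2F_1)=\int DF:\dif\ba^\varepsilon.
\]
Thus Proposition~\ref{prop:det} applies to $(\ba^\varepsilon,H^\varepsilon)$. In particular, $\overline a_{22}=\kappa$ a.e. Set
\[
\theta_y=\theta-\frac{\overline a_{12}(y)}{\kappa}\,r,\qquad q(y)=\frac{\det\overline{\ba}(y)}{\kappa},\qquad Q=\int_0^1q(y)\,\dif y.
\]
Note that $q(y)$ is the value of the quadratic form $\overline{\ba}(y)$ at $(1,-\overline a_{12}(y)/\kappa)$. Let $E_y$ be the set of edges of $O$ with $|r-y|<\delta$ at both ends. Since each $\nu_e$ has mass $1/2$, for a.e.\ $y\in[0,1]$ we have
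\begin{equation}\label{eq:strip}
\sum_{e\in E_y}(\nabla_er)^2\le4\delta\qquad\text{and}\qquad\sum_{e\in E_y}(\nabla_e\theta_y)^2\le4\delta q(y).
\end{equation}

Finally, we measure a cycle by its height $\beta_c=\osc_cr$ and its width
\[
\alpha_c=\begin{cases}1&\text{if $c$ surrounds }x_0,\\ 1\wedge\inf_{\lambda\in\R}\osc_c(\theta-\lambda r)&\text{otherwise,}\end{cases}
\]
where in the second case $\theta$ is lifted to a real function on $c$.

\begin{prop}\label{prop:Q}
If $O$ is good, then
\[
Q\le Cs|H(x_0)|+Cs^2\,\E^O\sum_c(\alpha_c\beta_c+\delta\alpha_c^2).
\]
\end{prop}

\begin{proof}
We estimate the two terms on the right of \eqref{eq:det}. By the Cauchy--Binet formula,
\[
\det(\psi*\ba^\varepsilon)=\sum_{\{e,e'\}}\omega_e^\varepsilon\omega_{e'}^\varepsilon\,(\nabla_eU^\varepsilon\wedge\nabla_{e'}U^\varepsilon)^2\,(\psi*\nu_e)(\psi*\nu_{e'}).
\]
Let the support of $\psi$ shrink to $0$. Since $U^\varepsilon$ is an embedding, two nonparallel segments can meet only at a common endpoint. The density of $\nu_e$ vanishes at the head of $e$, so only pairs with a common tail contribute in the limit. For such a pair, a linear change of variables bounds $\int(\psi*\nu_e)(\psi*\nu_{e'})$ by $|\nabla_eU^\varepsilon\wedge\nabla_{e'}U^\varepsilon|^{-1}$ once the support is small. We may therefore replace the last term of \eqref{eq:det} by
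\[
\sum_{\{e,e'\}:\ e^-=(e')^-}\big|\omega_e^\varepsilon\nabla_eU^\varepsilon\wedge\omega_{e'}^\varepsilon\nabla_{e'}U^\varepsilon\big|.
\]
Now let $\varepsilon\to0$. At a vertex other than $v_*$, at most two outgoing edges have $\omega_e>0$. Their vectors $\omega_e\nabla_eU$ sum to zero, so the vertex contributes nothing. At $v_*$ there are three such vectors, with sum zero. One is $(\pm H(x_0),0)$, and the others have second coordinate at most $1$ in absolute value. So the limit is at most $3|H(x_0)|$.

For the variance term, let $D_c$ be the image under $U^\varepsilon$ of the faces inside $c$. A variance is half the mean squared difference of two independent samples, so \eqref{eq:good} gives
\[
\Var_y(H^\varepsilon)\le16s\,\E^O\sum_c\Var_y(\mathbf 1_{D_c}).
\]
If $c$ does not surround $x_0$, then $D_c$ lifts to a subset of the convex hull of the lifted image of $c$. In the limit this hull lies in a horizontal band of height $\beta_c$, and for each $\lambda$ in a parallelogram of area $\beta_c\osc_c(\theta-\lambda r)$. Hence
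\[
\int_0^1\Var_y(\mathbf 1_{D_c})\,\dif y\le|D_c|\le\alpha_c\beta_c+o(1).
\]
If $c$ surrounds $x_0$, then $\alpha_c=1$, and $\mathbf 1_{D_c}$ is constant on $S_y$ unless $S_y$ meets the image of $c$ or of the seam. The image of the seam converges to a horizontal circle. So in this case the integral is at most $\beta_c+4\delta+o(1)$. Altogether,
\[
\kappa Q\le3|H(x_0)|+16s\,\E^O\sum_c(\alpha_c\beta_c+4\delta\alpha_c^2),
\]
and we conclude by \eqref{eq:kappa}.
\end{proof}

\begin{prop}\label{prop:Y}
We have $\E^O\sum_c\beta_c^2\le Cs^6$ and $\E^O\sum_c\alpha_c^2\le Cs^6(Q+\delta^{-2})$.
\end{prop}

\begin{proof}
The first bound is Proposition~\ref{prop:qv} with $\phi=r$, $j=0$ and $\rho=\cL r$. It shows that the cycles with $\beta_c>\delta/8$ contribute at most $Cs^6\delta^{-2}$ to the second expectation. Call the remaining cycles \emph{thin}.

Fix a smooth $\chi\colon\R\to[0,1]$ that equals $1$ on $[-1/4,1/4]$ and vanishes outside $(-1/2,1/2)$. For $y\in[0,1]$, let
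\[
\phi_y=\chi\big((r-y)/\delta\big)\exp(2\pi\mathrm i\,\theta_y),\qquad K_y=\cE(\phi_y)+\sum_v|\cL\phi_y(v)|.
\]
We attribute the term of each edge in $K_y$ to its tail. Call $v$ \emph{rough} if $v\in\{v_0,v_1\}$ or if some edge leaving $v$ has $|\nabla_er|>\delta/4$. By \eqref{eq:kappa}, there are at most $C\delta^{-2}$ rough vertices. Each contributes at most $C$ to $K_y$, and does so only for $y$ in a set of measure at most $3\delta$.

Any other vertex $v$ contributes nothing unless all the edges leaving it belong to $E_y$. By Taylor's formula, its contribution is then at most
\[
C\sum_{e:\,e^-=v}\big(\delta^{-2}(\nabla_er)^2+(\nabla_e\theta_y)^2\big),
\]
because the first-order terms of $\cL\phi_y(v)$ vanish by \eqref{eq:harm}. Using \eqref{eq:strip}, we get $\int_0^1K_y\,\dif y\le C(\delta^{-1}+\delta Q)$. Proposition~\ref{prop:qv}, applied with $j=0$ to the real and imaginary parts of $\phi_y$, now yields
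\begin{equation}\label{eq:phiy}
\int_0^1\E^O\sum_c(\osc_c\phi_y)^2\,\dif y\le Cs^6(\delta^{-1}+\delta Q).
\end{equation}

Let $c$ be thin. For $y$ in a subset of $[0,1]$ of measure at least $\delta/8$, we have $|r-y|\le\delta/4$ on $c$. For such $y$, all edges of $c$ lie in $E_y$, and we claim that
\begin{equation}\label{eq:alpha}
\alpha_c^2\le4(\osc_c\phi_y)^2+4\sum_{e\in c}(\nabla_e\theta_y)^2.
\end{equation}
We may assume that $\osc_c\phi_y<1/2$ and that $|\nabla_e\theta_y|<1/2$ on $c$. Since $\phi_y=\exp(2\pi\mathrm i\,\theta_y)$ on $c$, the values of $\theta_y$ on $c$ have real representatives with oscillation at most $\frac14\osc_c\phi_y$. The increments of these representatives agree with $\nabla_e\theta_y$ modulo $1$, and hence exactly. So $c$ does not surround $x_0$, and $\alpha_c\le\frac14\osc_c\phi_y$. This proves \eqref{eq:alpha}.

Integrate \eqref{eq:alpha} over these $y$ and sum over the thin cycles, which are edge-disjoint. By \eqref{eq:strip} and \eqref{eq:phiy},
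\[
\frac\delta8\,\E^O\sum_{c\text{ thin}}\alpha_c^2\le Cs^6(\delta^{-1}+\delta Q).\qedhere
\]
\end{proof}

\section{Winding numbers and the size exponent}\label{sec:proofs}

It remains to combine Propositions~\ref{prop:Q} and~\ref{prop:Y}, and then to return to Euclidean coordinates.

\begin{proof}[Proof of Theorem~\ref{thm:winding}]
By Lemma~\ref{lem:good}, it suffices to treat a good orientation $O$ and a face $x_0$ with $H(x_0)\ne0$. Let $Y=\E^O\sum_c\alpha_c^2$. Then $\E^Od(x_0,x_\infty)\le Y$, so \eqref{eq:good} gives
\begin{equation}\label{eq:HY}
H(x_0)^2\le16sY.
\end{equation}
By the Cauchy--Schwarz inequality and Proposition~\ref{prop:Y}, we have $\E^O\sum_c\alpha_c\beta_c\le Cs^3\sqrt Y$. Proposition~\ref{prop:Q} and \eqref{eq:HY} then give $Q\le Cs^5\sqrt Y+Cs^2\delta Y$. Inserting this in Proposition~\ref{prop:Y}, we find an absolute constant $C_0>2$ such that
\[
Y\le C_0\big(s^{11}\sqrt Y+s^8\delta Y+s^6\delta^{-2}\big).
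\]
With $\delta=(2C_0s^8)^{-1}$, this implies $Y\le Cs^{22}$. The theorem follows from \eqref{eq:HY}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:size}]
The squares with $i+j\equiv L\pmod2$ form a grid of side $L+1$, in which neighbors share a vertex. Effective resistances in such a grid are $O(\log n)$, and hence so are those in $\Gamma_L$. Thus $s\le C\log n$.

Let $\phi$ be one of the two coordinate functions divided by $L+1$, so that $|\phi|\le1$ and $\cE(\phi)\le C$. Write $g_e$ for the mean of the values of $g$ at the two ends of $e$. The quantity $g_e\nabla_e\phi$ changes sign when $e$ is reversed, so
\[
\langle g,\cL\phi\rangle=\sum_eg_e\nabla_e\phi-\frac12\sum_e\nabla_e\phi\,\nabla_eg,\qquad
\sum_eg_e\nabla_e\phi=\sum_{x\ne x_\infty}H(x)\sum_{e\in\partial x}g_e\nabla_e\phi,
\]
with each $\partial x$ oriented counterclockwise. Summation by parts turns the inner sum into $-\sum_{e\in\partial x}(\phi_e-\phi_x)\nabla_eg$, where $\phi_x$ is the value of $\phi$ at the center of $x$. Therefore \eqref{eq:jrho} holds with $\rho=0$ and $|j_e|\le C(1+\max|H|)/L$.

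Apply Proposition~\ref{prop:qv} to both coordinates. Since $|H|\le n$, Theorem~\ref{thm:winding} gives
\[
\E[X]\le CL^2s^5\big(1+\E\max_xH(x)^2\big)\le Cn(\log n)^{28}.
\]

We now return to the circuit on the graph without midpoints. Sort the intervals $[u,u+t]$, $0\le u<n$, by the residue of $u$ modulo $t$. The intervals in one class do not overlap, and all but at most one of them lie in $[0,n]$. Hence
\[
\sum_{u=0}^{n-1}\big(\diam\{X_u,\dots,X_{u+t}\}\big)^2\le2t[X].
\]
The law of $X$ is invariant under time shifts, so taking expectations gives the upper bound in \eqref{eq:size}. For the lower bound, a subset of $\Z^2$ of diameter $D\ge1$ spans at most $2(D+1)^2\le8D^2$ edges, while $X$ uses $t$ distinct edges between times $0$ and $t$.
\end{proof}

\appendix
\section{Unimodularity and Tutte's theorem on the torus}\label{sec:known}

The first result is Bouchet's unimodularity theorem \cite{Bou87}, combined with the circuit-counting formula of Cohn and Lempel \cite{CL72}; see also \cite{MP96}. The matrix in it is the signed interlacement matrix of the reference circuit.

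\begin{thm}\label{thm:bouchet}
Fix an Eulerian circuit of a finite directed graph with all out-degrees at most $2$, with loops and multiple edges allowed. There is a real skew-symmetric matrix $A$, indexed by the vertices of out-degree $2$, with the following property. For each set $S$ of these vertices, the principal minor $\det A_S$ equals $1$ if changing the transitions at the vertices of $S$ gives an Eulerian circuit, and equals $0$ otherwise.
\end{thm}

The second result is the version of Tutte's embedding theorem due to Gortler, Gotsman and Thurston \cite{GGT06}; see also \cite{LWZ24}. The weights in it need not be symmetric.

\begin{thm}\label{thm:tutte}
Lift a simplicial triangulation of $\T^2$ to $\R^2$. Let $U$ map the lifted vertices to $\R^2$, with $U(v+z)=U(v)+z$ for $z\in\Z^2$. Suppose that there are strictly positive periodic weights $\omega_e$ on the directed edges such that $\sum_{e:\,e^-=v}\omega_e\nabla_eU=0$ for every $v$. Then the piecewise linear extension of $U$ induces a homeomorphism of $\T^2$.
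\end{thm}

\end{document}
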